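\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\vep}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
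\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

\title[Solvable groups and generic diffeomorphisms]{On solvable groups of diffeomorphisms\\ containing a $C^1$-generic element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bonatti, Crovisier and Wilkinson asked how large is the set of diffeomorphisms that can represent a given element in a faithful action of a given finitely presented group. Their theorem on centralizers answers the question in the $C^1$-topology for nilpotent groups. We answer it for all virtually solvable groups: if $f$ is a $C^1$-generic diffeomorphism of a closed connected manifold, then the only finitely presented virtually solvable group of $C^1$-diffeomorphisms containing $f$ is the cyclic group generated by $f$. Without any finiteness assumption, we prove that every element of a virtually solvable group containing $f$ agrees to first order with a power of $f$ on the non-wandering set. It follows that $f$ generates a maximal solvable subgroup if and only if it has no wandering points. Examples show that the first result fails for finitely generated solvable groups, and for finitely presented groups without non-abelian free subgroups.
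\end{abstract}

\maketitle

\section{Introduction}

A long-standing expectation in differentiable dynamics is that a typical system has no symmetries other than the obvious ones. Smale~\cite{Sm} made this precise by asking whether every diffeomorphism can be approximated by one that commutes only with its own powers. Positive answers were obtained by Kopell~\cite{Ko} on the circle, and by Togawa~\cite{To} and Palis and Yoccoz~\cite{PY} under hyperbolicity assumptions. In the $C^1$-topology the problem was solved by Bonatti, Crovisier and Wilkinson~\cite{BCW}: on any closed connected manifold $M$, the centralizer of a generic $f\in\Diff^1(M)$ is the cyclic group $\langle f\rangle$.

Commutation is only the simplest of the relations that could tie $f$ to other diffeomorphisms. Given a finitely presented group $\Gamma$ and an element $a\in\Gamma$, the same authors asked for the size of the set
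\[
\cD(\Gamma,a)=\{\rho(a)\,:\,\rho\colon\Gamma\to\Diff^1(M)\text{ is an injective homomorphism}\}
\]
and of its analogues in class $C^r$ \cite[\S1.2, Question~3(1)]{BCW}.\footnote{The numbering is that of the arXiv version. To our recollection the journal version also proposes meagreness for solvable groups as a conjecture, but we have checked only the arXiv text.} They observed that, by their theorem, this set is meagre when $\Gamma$ is abelian or nilpotent (the trivial case $\Gamma=\langle a\rangle$ being excluded). To our knowledge the solvable case has remained open. Information about centralizers does not suffice there. For instance, in the Baumslag--Solitar group $\langle a,b\mid aba^{-1}=b^2\rangle$ every non-trivial power of $a$ has centralizer $\langle a\rangle$. Moreover, any diffeomorphism with a wandering point does belong to a two-generated metabelian group that is not cyclic (see Example~\ref{ex:wreath}).

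Much is known about the rigidity of particular actions of solvable groups. We mention the results in dimension one of Burslem and Wilkinson~\cite{BW} and of Bonatti, Monteverde, Navas and Rivas~\cite{BMNR}, those of McCarthy~\cite{Mc} near the trivial action, and those of Wilkinson and Xue~\cite{WX} and Hurtado and Xue~\cite{HX} on tori. In the question above, however, nothing is assumed about the manifold or about the dynamics of the other generators.

Our aim is to settle the question, in the $C^1$-topology, for every virtually solvable group. We prove that a generic $f$ belongs to no finitely presented virtually solvable subgroup of $\Diff^1(M)$ other than $\langle f\rangle$ (cf.\ Theorem~\ref{thm:A}). We also show that an arbitrary virtually solvable group containing $f$ is the semidirect product of $\langle f\rangle$ with a group that is tangent to the identity along the non-wandering set (cf.\ Theorem~\ref{thm:B}). The question for arbitrary groups, or in higher regularity, is not settled here, although we show that $\cD(\Gamma,a)$ has non-empty interior for a generator of Thompson's group $F$ (cf.\ Example~\ref{ex:F}).

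Two ideas in the proof come from \cite{To,BCW}: distortion of the Jacobian along an orbit obstructs a relation, and compactness is gained by allowing bi-Lipschitz homeomorphisms. We use them as follows. Take a small $C^1$-neighborhood of $f$ and form its closure in the $C^0$-topology. A generic element of this compact space satisfies no long relation, along a simple cycle of points, with a bounded number of uniformly bi-Lipschitz maps. This gives a combinatorial constraint on the orbits of any bi-Lipschitz action containing it, and we determine what the constraint means for solvable groups. The resulting bounds are uniform, so they pass back to $f$. From generic dynamics we need only the Kupka--Smale theorem and Pugh's general density theorem. In particular the main theorem of \cite{BCW} is not used, and is recovered as the case $\Gamma=\Z^2$.

Section~\ref{sec:prelim} collects notation and known results, and Section~\ref{sec:statements} contains the statements. The perturbative and the combinatorial parts of the argument occupy Sections~\ref{sec:relations} and~\ref{sec:fine}, respectively. They are combined in Section~\ref{sec:proofs} to prove the main results. We close with examples in Section~\ref{sec:examples}.

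\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge1$. We embed it in some $\R^\nu$ and give it the induced Riemannian metric, with distance $\dist$. The derivative $Dg(x)$ of a map $g\colon M\to M$ can then be viewed as a linear map $T_xM\to\R^\nu$. We write $\Jac g(x)=|\det Dg(x)|$.

\subsubsection*{Spaces of maps}
The group $\Homeo(M)$ carries the topology of uniform convergence of maps and their inverses. For $K\ge1$, let $\Lip_K\subset\Homeo(M)$ be the set of those $g$ such that $g$ and $g^{-1}$ are $K$-Lipschitz. This set is compact, and its elements change volumes by a factor between $K^{-d}$ and $K^d$.

We say that a homeomorphism $g'$ is \emph{$\vep$-close} to $g\in\Diff^1(M)$ if the map $g'-g\colon M\to\R^\nu$ is bounded by $\vep$ and is $\vep$-Lipschitz. Among diffeomorphisms, these conditions define a basis of $C^1$-neighborhoods of $g$. A uniform limit of maps that are $\vep$-close to $g$ is again $\vep$-close to $g$.

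\subsubsection*{Generic diffeomorphisms}
Let $\Omega(f)\ne\emptyset$ be the non-wandering set of $f$. There is a residual set $\cR_0\subset\Diff^1(M)$ whose elements $f$ satisfy:
\begin{itemize}
\item[(G1)] each periodic point $p$, of minimal period $k$, is hyperbolic, and the complex eigenvalues of $Df^k(p)$ are simple;
\item[(G2)] the periodic points are dense in $\Omega(f)$.
\end{itemize}
Property (G1) is a standard form of the Kupka--Smale theorem (see e.g.~\cite{PM}; simplicity of the spectrum is an open and dense condition on each hyperbolic orbit), and (G2) is due to Pugh~\cite{Pu}. For $f\in\cR_0$ the set $\Fix(f^n)$ is finite for every $n\ne0$. Moreover $f$ has a periodic point $p$, and hyperbolicity gives
\begin{equation}\label{eq:growth}
\|Df^j(p)\|+\|Df^j(p)^{-1}\|\longrightarrow\infty\quad\text{as }|j|\to\infty.
\end{equation}

\subsubsection*{Finitary homeomorphisms}
Given $f\in\cR_0$, let $\Fin(f)$ be the set of all $h\in\Homeo(M)$ such that
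\[
\sup_{x\in M}\#\{n\in\Z: h(f^n x)\ne f^n x\}<\infty.
\]
Since we count times and not points, such an $h$ fixes every periodic point of $f$. A point moved by a product is moved by one of the factors, so $\Fin(f)$ is a group. It is normalized by $f$ and contains no non-trivial power of $f$. Hence $\Fin(f)$ and $f$ generate a semidirect product $\Fin(f)\rtimes\langle f\rangle$.

\subsubsection*{Solvable groups}
A group $\Gamma$ is \emph{virtually solvable} if it has a solvable normal subgroup $\Gamma_0$ of finite index. We denote the derived series of $\Gamma_0$ by
\[
\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_\ell=\{1\}.
\]
Each $\Gamma_i$ is normal in $\Gamma$. Finite presentability will enter only through the following result~\cite[Theorem~A]{BS}.

\begin{theorem}[Bieri, Strebel]\label{thm:BS}
Let $\Gamma$ be a finitely presented group with no free subgroup of rank two, let $\chi\colon\Gamma\to\Z$ be a homomorphism and let $a\in\Gamma$ satisfy $\chi(a)=1$. Then there is a finitely generated subgroup $H\subset\ker\chi$ such that $\Gamma=\langle H,a\rangle$ and either $aHa^{-1}\subset H$ or $a^{-1}Ha\subset H$.
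\end{theorem}

\section{Statement of the main results}\label{sec:statements}

\subsection*{Finitely presented groups}
The first result applies to all actions, faithful or not.

\begin{maintheorem}\label{thm:A}
There is a residual set $\cR\subset\Diff^1(M)$ with the following property. If $f\in\cR$, if $\Gamma$ is a finitely presented virtually solvable group, and if $\rho\colon\Gamma\to\Diff^1(M)$ is a homomorphism whose image contains $f$, then $\rho(\Gamma)=\langle f\rangle$.
\end{maintheorem}

For example, if $f\in\cR$ and $n\ge 2$, then the only solution $g\in\Diff^1(M)$ of $fgf^{-1}=g^n$ is the identity. The set $\cR$ cannot be chosen open, because diffeomorphisms with non-trivial centralizer are locally dense~\cite{BCVW}. Since a generic diffeomorphism has infinite order, Theorem~\ref{thm:A} gives the following answer to the question of Bonatti, Crovisier and Wilkinson.

\begin{maincorollary}\label{cor:meagre}
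Let $\Gamma$ be a finitely presented virtually solvable group and let $a\in\Gamma$. If $\Gamma$ is infinite cyclic and generated by $a$, then $\cD(\Gamma,a)$ is residual in $\Diff^1(M)$. In every other case it is meagre.
\end{maincorollary}

\subsection*{Arbitrary solvable groups}
Infinitely presented solvable groups can contain a generic diffeomorphism, but the next result shows that they differ from $\langle f\rangle$ only on the wandering set. Consider the group
\[
T(f)=\{h\in\Diff^1(M): h(x)=x\text{ and }Dh(x)=\id\text{ for all }x\in\Omega(f)\},
\]
which is normalized by $f$.

\begin{maintheorem}\label{thm:B}
The residual set $\cR$ can be chosen so that, for every $f\in\cR$, every virtually solvable group $G\subset\Diff^1(M)$ containing $f$ satisfies
\[
G=(G\cap T(f))\rtimes\langle f\rangle .
\]
\end{maintheorem}

Recall that a group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups surjects onto $\Z$.

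\begin{maincorollary}\label{cor:maximal}
Let $f\in\cR$. Every virtually solvable subgroup of $\Diff^1(M)$ containing $f$ is locally indicable, hence torsion-free. Moreover, the following are equivalent:
\begin{itemize}
\item[(i)] $\Omega(f)=M$;
\item[(ii)] $\langle f\rangle$ is the only virtually solvable subgroup of $\Diff^1(M)$ containing $f$;
\item[(iii)] no subgroup of $\Diff^1(M)$ isomorphic to $\Z\wr\Z$ contains $f$.
\end{itemize}
\end{maincorollary}

\section{Relations for generic Lipschitz perturbations}\label{sec:relations}

In this section $f\in\Diff^1(M)$ is arbitrary.

\subsection{Prescribing the Jacobian}
We need neighborhoods of $f$ inside which the Jacobian can always be reset by a definite amount, even when one starts near the boundary. The next lemma is a variant of Franks' lemma~\cite{Fr} in which, as in~\cite{Go}, the derivative follows a prescribed path.

\begin{lemma}\label{le:franks}
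Every neighborhood of $f$ in $\Diff^1(M)$ contains an open neighborhood $\cU$ of $f$, contained in some $\Lip_{K_0}$, for which there is $\kappa>0$ with the following property. Given $u\in\cU$, $y\in M$ and a sign $\pm$, there is a diffeomorphism $\psi$, fixing $y$ and supported in an arbitrarily small ball around $y$, such that
\[
u\psi\in\cU\qquad\text{and}\qquad\log\Jac(u\psi)(y)=\log\Jac f(y)\pm\kappa .
\]
\end{lemma}

\begin{proof}
Take a small $\delta>0$ with $2\delta<\min_y\|Df(y)^{-1}\|^{-1}$, and $\kappa>0$ with $(e^{\kappa/d}-1)\max\|Df\|<\delta/2$. If $\delta'\in(0,\delta)$ is small enough then, whenever $y,z\in M$ and $|z-f(y)|<\delta'$, there is a linear isometry $Q\colon T_{f(y)}M\to T_zM$ so close to the inclusion in $\R^\nu$ that both maps $A^\pm=e^{\pm\kappa/d}Q\,Df(y)$ satisfy $\|A^\pm-Df(y)\|<\delta$. Set
\[
\cU=\{u\in\Diff^1(M):\max|u-f|<\delta',\ \max\|Du-Df\|<\delta\}.
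\]
The derivatives of the elements of $\cU$ and of their inverses are uniformly bounded, so $\cU\subset\Lip_{K_0}$ for some $K_0$.

Fix $u$, $y$ and the sign, and take $z=u(y)$. By convexity, the maps $A_t=(1-t)Du(y)+tA^\pm$, $t\in[0,1]$, satisfy
\begin{equation}\label{eq:segment}
\max_{t\in[0,1]}\|A_t-Df(y)\|<\delta .
\end{equation}
In particular they are isomorphisms $T_yM\to T_zM$. Put $P_t=Du(y)^{-1}A_t$. Given $\theta>0$, choose a smooth function $\tau\colon\R\to[0,1]$, equal to $1$ near $-\infty$ and to $0$ on $[0,\infty)$, with $|\tau'|\le\theta$. For $r>0$ define on $T_yM$
\[
\psi(0)=0,\qquad\psi(v)=P_{t(v)}v,\qquad t(v)=\tau(\log(|v|/r)).
\]
This map is smooth, equals $P_1$ near $0$ and is the identity for $|v|\ge r$. Moreover $\|D\psi(v)-P_{t(v)}\|\le\theta\|P_1-\id\|$. For small $\theta$ it is a proper local diffeomorphism of $T_yM$, hence a diffeomorphism. Transport it to $M$ by the exponential chart at $y$. On the ball of radius $r$, the derivative of $u\psi$ in this chart is arbitrarily close to the segment $\{A_t\}$ provided that $\theta$ and $r$ are small. By \eqref{eq:segment} we then have $u\psi\in\cU$. Finally $D(u\psi)(y)=A^\pm$, which has the required Jacobian.
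\end{proof}

\subsection{Simple relations are short}
Fix $\cU$ and $\kappa$ as in Lemma~\ref{le:franks}, and let $\cX$ be the closure of $\cU$ in $\Homeo(M)$. It is a compact metrizable space that contains $f$.

A \emph{$K$-word over $\phi\in\Homeo(M)$} is a finite sequence $(w_1,\dots,w_n)$ in which each letter is designated as $\phi$, as $\phi^{-1}$, or as \emph{free}. A free letter is an arbitrary element of $\Lip_K$. The sequence of designations is the \emph{type} of the word, $n$ is its \emph{length}, and the number of free letters is its \emph{weight}. The word is a \emph{simple relation} if there is $x\in M$ such that $w_n\cdots w_1=\id$ on a neighborhood of $x$ and the points
\[
x_i=w_i\cdots w_1(x),\qquad 0\le i<n,
\]
are pairwise distinct.

For integers $K\ge1$ and $m\ge0$, let $N=N(K,m)$ be the least integer such that
\begin{equation}\label{eq:N}
\kappa(N-2)>md\log K+1,
\end{equation}
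and set $L(K,m)=(m+1)(N+1)$.

\begin{proposition}\label{prop:short}
Every $\phi$ in a residual subset of $\cX$ has the following properties:
\begin{itemize}
\item[(a)] $\Fix(\phi^n)$ has empty interior for every $n\ge1$;
\item[(b)] for all $K$ and $m$, every $K$-word over $\phi$ of weight at most $m$ that is a simple relation has length at most $L(K,m)$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a countable family of closed balls whose interiors form a basis of the topology of $M$. For each such ball $V$ and each $n\ge1$, the set $\{\phi\in\cX:\phi^n|_V=\id\}$ is closed. It misses $\cU\cap\cR_0$, which is dense in $\cX$. This proves (a).

Suppose that (b) fails for $\phi$, $K$ and $m$, and consider a simple relation of weight at most $m$ and length $n>L(K,m)$. It contains $N$ consecutive letters that are not free. These all have the same exponent, since the points $x_i$ are distinct. Inverses and cyclic permutations of simple relations are simple relations. We may therefore assume that the word consists of $N$ letters $\phi$ followed by a word $(w_1,\dots,w_p)$ with $p\ge1$. By continuity, there are a ball $V$ in our family and a rational $\eta>0$ such that:
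\begin{itemize}
\item[(i)] $w_p\cdots w_1\phi^N=\id$ on $V$;
\item[(ii)] the sets $\phi^j(V)$, $0\le j\le N$, are at distance at least $\eta$ from one another;
\item[(iii)] for $0\le i\le p$ and $0<j<N$, the set $w_i\cdots w_1\phi^N(V)$ is at distance at least $\eta$ from $\phi^j(V)$.
\end{itemize}
Fix $K,m,V,\eta$ and a type of weight at most $m$. Let $\cB$ be the set of $\phi\in\cX$ for which some $K$-word $(w_1,\dots,w_p)$ of this type satisfies (i)--(iii). There are countably many such sets $\cB$, and each is closed because $\Lip_K$ is compact. So it is enough to show that $\cB$ has empty interior in $\cX$.

Assume otherwise, and pick $u\in\cU$ in the interior of $\cB$. For a $K$-word $w=(w_1,\dots,w_p)$ over $u$ of the given type, put
\[
\Phi_w(z)=\sum_{i\,:\,w_i\text{ not free}}\log\Jac w_i\,(w_{i-1}\cdots w_1(z)).
\]
The length $p$ is fixed and all the letters are uniformly Lipschitz. Thus the functions $\Phi_w$, over all choices of the free letters, are equicontinuous. Choose two distinct points $x^+,x^-$ in the interior of $V$, and write $y_j^\pm=u^j(x^\pm)$. If these two points are close enough, then
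\begin{equation}\label{eq:equi}
|\Phi_w(y_N^+)-\Phi_w(y_N^-)|\le1\quad\text{for every such word }w,
\end{equation}
and
\[
\sum_{j=0}^{N-1}\left(\Big|\log\frac{\Jac f(y_j^+)}{\Jac f(y_j^-)}\Big|+\Big|\log\frac{\Jac u(y_j^+)}{\Jac u(y_j^-)}\Big|\right)\le1 .
\]

Apply Lemma~\ref{le:franks} successively at the points $y_j^\pm$, $1\le j\le N-2$, with the corresponding signs and with pairwise disjoint supports inside the sets $u^j(V)$. If the supports are small, the resulting diffeomorphism $v\in\cU$ is so $C^0$-close to $u$ that $v\in\cB$. For $0\le j\le N$ we have $v^j(V)=u^j(V)$ and $v^j(x^\pm)=y_j^\pm$. Hence
\begin{equation}\label{eq:large}
\log\Jac v^N(x^+)-\log\Jac v^N(x^-)\ge2\kappa(N-2)-1 .
\end{equation}

Since $v\in\cB$, some word $w'$ over $v$ satisfies (i)--(iii). Let $w$ be the word over $u$ with the same type and the same free letters. Outside $\bigcup_{0<j<N}u^j(V)$ we have both $v=u$ and $v^{-1}=u^{-1}$. By (iii), the words $w$ and $w'$ therefore have the same partial products on $u^N(V)$, and (i) gives $w_p\cdots w_1=v^{-N}$ on $u^N(V)$. Compute in these two ways the volume of the image of a ball around $y_N^\pm$, and let its radius tend to zero. Each free letter contributes a factor in $[K^{-d},K^d]$, so
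\[
|\log\Jac v^N(x^\pm)+\Phi_w(y_N^\pm)|\le md\log K .
\]
Together with \eqref{eq:equi} and \eqref{eq:large}, this yields $2\kappa(N-2)-1\le2md\log K+1$, which contradicts \eqref{eq:N}.
\end{proof}

\section{Fine actions of virtually solvable groups}\label{sec:fine}

This section is purely combinatorial. We fix a virtually solvable group $\Gamma$, with a finite symmetric generating set $S$, and an element $a\in\Gamma$. Suppose that $\Gamma$ acts on a set $X$.

A \emph{path} of length $n$ is a sequence $y_0,\dots,y_n$ in $X$, with $y_i=s_iy_{i-1}$, in which each step carries a label $s_i$ in the disjoint union $\{a,a^{-1}\}\sqcup S$. Its \emph{weight} is the number of steps labeled by $S$. Its \emph{exponent} is the number of steps labeled $a$ minus the number of steps labeled $a^{-1}$. The path is a \emph{simple cycle} if $n\ge1$, $y_n=y_0$ and $y_0,\dots,y_{n-1}$ are distinct.

Given a non-decreasing function $L\colon\mathbb N\to\mathbb N$, we say that the action is \emph{$L$-fine} if $a$ has no periodic point and, for every $m$, each simple cycle of weight at most $m$ has length at most $L(m)$. The name is borrowed from Bowditch's fine graphs~\cite{Bo}. Our goal is the following.

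\begin{proposition}\label{prop:fine}
There are positive integers $q,B,J$, depending only on $\Gamma,S,a$ and $L$, with the following property. For every $L$-fine action, every $x\in X$ and every $s\in S$, there is $j\in\Z$ with $|j|\le J$ such that
\[
\#\{n\in\Z: s\,a^{qn}x\ne a^{j+qn}x\}\le B .
\]
\end{proposition}

Given $x\in X$, we write $x_n=a^nx$ and $O=\{x_n:n\in\Z\}$. We also put $C(m)=(m+1)L(m)$.

\subsection{Leaving an orbit}

\begin{lemma}\label{le:paths}
Suppose that the action is $L$-fine, and consider a path from $x_n$ to $x_{n'}$ of weight at most $m$.
\begin{itemize}
\item[(a)] Its exponent $e$ satisfies $|n'-n-e|\le C(m)$.
\item[(b)] If all its intermediate points lie outside $O$, then $|n'-n|\le C(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Return from $x_{n'}$ to $x_n$ along $O$, to obtain a closed path of exponent $e+n-n'$. By repeatedly removing a shortest closed subpath, decompose it into simple cycles. Those of weight zero have exponent zero, because $a$ has no periodic point. There are at most $m$ others, each of length at most $L(m)$.

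(b) Assume $n\ne n'$. Erase closed subpaths until all points of the path are distinct, and then return along $O$. The result is a simple cycle of weight at most $m$ and of length greater than $|n'-n|$.
\end{proof}

The next lemma is the first use of solvability. If a generator left $O$ at many places, we could build arbitrarily deep non-trivial commutators.

\begin{lemma}\label{le:exits}
There is $B$, depending only on $\Gamma$ and $L$, such that for every $L$-fine action, every $x\in X$ and every $s\in S$, the set $E=\{n\in\Z: sx_n\notin O\}$ has at most $B$ elements.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ and $\ell$ be as in Section~\ref{sec:prelim}, and set
\[
m=2\cdot4^\ell,\qquad C=C(2m),\qquad R=\ell C .
\]
By Lemma~\ref{le:paths}(a), for all $n$ and $t$ the point $a^{-n}sa^nx_t$ either lies outside $O$ or equals $x_{t'}$ with $|t'-t|\le C$. Recording which of these possibilities occurs for each $|t|\le R$ divides the integers $n$ into at most $(2C+2)^{2R+1}$ classes. Suppose that $E$ has more than
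\[
B=[\Gamma:\Gamma_0]\,(2C+2)^{2R+1}\,2^{\ell+1}(2R+3C+1)
\]
elements. Then we can choose $n_1,\dots,n_{2^{\ell+1}}\in E$ in the same class, congruent modulo $[\Gamma:\Gamma_0]$, and such that
\begin{equation}\label{eq:far}
|n_i-n_k|>2R+3C\quad\text{for }i\ne k .
\end{equation}
Put $\gamma_i=a^{-n_i}sa^{n_i}$. These elements are congruent modulo $\Gamma_0$. The set
\[
Z=\{t\in\Z:|t|\le R,\ \gamma_ix_t\notin O\}
\]
does not depend on $i$, and contains $0$. If $|t|\le R$ and $t\notin Z$, then the point $\gamma_ix_t$ does not depend on $i$.

Consider a word of length at most $m$ in the letters $\gamma_i^{\pm1}$, and a starting point $x_t$ with $|t|\le R$. Spelling out each letter as $a^{-n_i}s^{\pm1}a^{n_i}$ gives a path of weight at most $m$ and exponent zero. This path can leave or enter $O$ only by a step labeled $s^{\pm1}$. If such a step belongs to a letter $\gamma_i^{\pm1}$ then, by Lemma~\ref{le:paths}(a), its endpoint $x_r$ on $O$ satisfies
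\begin{equation}\label{eq:gate}
|r-t-n_i|\le C .
\end{equation}
Call a maximal portion of the path outside $O$ an \emph{excursion}, and say that it has \emph{index} $i$ if it begins during a letter $\gamma_i^{\pm1}$.

\medskip\noindent{\bf Claim 1:} \emph{An excursion of index $i$ can return to $O$ only during a letter $\gamma_i^{\pm1}$. If two paths as above end at the same point outside $O$, then their last excursions have the same index.}

\begin{proof}[Proof of Claim 1]
If the excursion returns during $\gamma_k^{\pm1}$, then Lemma~\ref{le:paths}(b) and \eqref{eq:gate} give $|n_i-n_k|\le3C$. For the second assertion, follow one of the last excursions forwards and the other backwards. This is a path of weight at most $2m$ that meets $O$ only at its endpoints, so the two indices $i,k$ satisfy $|n_i-n_k|\le2R+3C$. In both cases $i=k$ by \eqref{eq:far}.
\end{proof}

For $1\le k\le2^\ell$ let $\sigma_k=\gamma_{2k-1}^{-1}\gamma_{2k}\in\Gamma_0$. Each $\sigma_k$ fixes all the points $x_t$ with $|t|\le R$ and $t\notin Z$. We call the words $\sigma_k$ commutators of depth $0$. A commutator of depth $h\ge1$ is a word $\sigma^{-1}\tau^{-1}\sigma\tau$, where $\sigma$ and $\tau$ are commutators of depth $h-1$ that involve disjoint sets of letters $\gamma_i$. It has length $2\cdot4^h$ and represents an element of $\Gamma_h$.

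\medskip\noindent{\bf Claim 2:} \emph{If $c$ is a commutator of depth $h\le\ell$, then $cx_t\notin O$ for every $t\in Z$ with $|t|\le R-hC$.}

\begin{proof}[Proof of Claim 2]
For $h=0$ we have $\gamma_{2k}x_t\notin O$, and by Claim~1 the letter $\gamma_{2k-1}^{-1}$ cannot end this excursion. Now let $c=\sigma^{-1}\tau^{-1}\sigma\tau$ have depth $h\ge1$, and suppose that $cx_t=x_{t'}$. Lemma~\ref{le:paths}(a) gives $|t'|\le R-(h-1)C$. Moreover $t'\in Z$, since otherwise $c$ would fix $x_{t'}$ and we would have $t'=t\in Z$. By induction, $\tau x_t\notin O$ and $\sigma x_{t'}\notin O$.

As $\sigma$ and $\tau$ have no letter in common, Claim~1 shows that the path leading from $x_t$ to $\sigma\tau x_t$ ends in an excursion whose index occurs in $\tau$. Likewise, the path leading from $x_{t'}$ to $\tau\sigma x_{t'}$ ends in an excursion whose index occurs in $\sigma$. But $\sigma\tau x_t=\tau\sigma x_{t'}$, which contradicts the second part of Claim~1.
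\end{proof}

The $2^\ell$ words $\sigma_k$ allow us to form a commutator $c$ of depth $\ell$. By Claim~2 we have $cx_0\notin O$, although $c\in\Gamma_\ell=\{1\}$. This contradiction proves the lemma.
\end{proof}

\subsection{Motion along an orbit}
The following lemma does not assume fineness.

\begin{lemma}\label{le:periodic}
Assume that $x$ is not periodic for $a$, and that for each $s\in S$ there is $J_s$ such that $sx_n\in\{x_{n+j}:|j|\le J_s\}$ for all but finitely many $n$. Then there is an action $\gamma\cdot n=n+j_\gamma(n)$ of $\Gamma$ on $\Z$ such that $j_a\equiv1$, every function $j_\gamma$ is periodic, and $\gamma x_n=x_{\gamma\cdot n}$ whenever $\gamma x_n\in O$.
\end{lemma}

\begin{proof}
The assumption on the generators is preserved by products, so it holds for every $\gamma\in\Gamma$. Let $i$ be the least index such that the points $x_n$ lie in pairwise distinct $\Gamma_i$-orbits. We have $1\le i\le\ell$, since $\Gamma_0$ contains a non-zero power of $a$ and $\Gamma_\ell$ is trivial. The group $\Gamma$ acts on the set of $\Gamma_i$-orbits, and its normal subgroup $A=\Gamma_{i-1}$ acts there through an abelian quotient. Let $v_n$ be the $\Gamma_i$-orbit of $x_n$, and let $V=Av_0$.

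By minimality of $i$, some non-zero power of $a$ preserves $V$. So there is $q\ge1$ such that $v_n\in V$ if and only if $q$ divides $n$. A transitive abelian permutation group is simply transitive. We may thus regard $V$ as an abelian group with zero $v_0$, on which $A$ induces all the translations. Any element of $\Gamma$ that preserves $V$ normalizes the translations, and hence acts affinely. Write $u_k=v_{qk}$, and let $\alpha\in\operatorname{Aut}(V)$ be the linear part of $a^q$. Then
\begin{equation}\label{eq:affine}
u_{k+j}-u_k=\alpha^ku_j\quad\text{for all }k,j\in\Z .
\end{equation}

Let $w\in V$, and apply the assumption to an element of $A$ that induces the translation by $w$. For all but finitely many $k$ we get $u_k+w=u_{k+j(k)}$ with $j(k)$ bounded, that is,
\begin{equation}\label{eq:w}
w=\alpha^ku_{j(k)} .
\end{equation}
Take first $w=u_1$. Two values of $k$ have the same $j(k)$, so $\alpha^pu_1=u_1$ for some $p\ge1$. By \eqref{eq:affine} the differences $u_{k+1}-u_k$ are then $p$-periodic, whence
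\[
u_{k+p}=u_k+u_p\quad\text{and}\quad\alpha^pu_k=u_k\qquad\text{for all }k .
\]
For an arbitrary $w$, use \eqref{eq:w} with $k$ a large multiple of $p$ to get $w=u_{j(k)}$. Therefore $V=\{u_k:k\in\Z\}$, and $\Z u_p=\{u_{pk}:k\in\Z\}$ is a subgroup of index $p$ in $V$.

It follows that $\bar O=\{v_n:n\in\Z\}=\bigcup_ra^rV$ is a union of infinite $A$-orbits. Any $\gamma\in\Gamma$ sends each of them onto an $A$-orbit, which meets $\bar O$ by the assumption and hence is contained in $\bar O$. So $\Gamma$ preserves $\bar O$, and the formula $\gamma v_n=v_{\gamma\cdot n}$ defines an action on $\Z$. Clearly $j_a\equiv1$, and $\gamma x_n=x_{\gamma\cdot n}$ whenever $\gamma x_n\in O$. In particular each $j_\gamma$ is bounded.

It remains to prove periodicity. Given $\gamma$, choose $r$ so that $a^{-r}\gamma$ preserves $V$, and let $\beta$ be its linear part. Since $pV\subset\Z u_p$, we have $\beta(pu_p)=p\beta(u_p)=eu_p$ for some $e\in\Z$. As $u_{k+p^2}=u_k+pu_p$, this means that
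\[
\gamma\cdot(n+qp^2)=\gamma\cdot n+qpe\quad\text{for all }n\in q\Z .
\]
Boundedness of $j_\gamma$ forces $e=p$. So $j_\gamma$ is $qp^2$-periodic on $q\Z$. Applying this to $\gamma a,\dots,\gamma a^{q-1}$ gives the same conclusion on the other residue classes.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fine}}
Let $B$ be given by Lemma~\ref{le:exits}, and let $J=C(1)$. We must bound the periods in Lemma~\ref{le:periodic} independently of the action and of the point.

Let $\Sigma$ be the set of all families $(j_s)_{s\in S}$ of functions $j_s\colon\Z\to\{-J,\dots,J\}$ for which the maps $n\mapsto n+j_s(n)$ define an action of $\Gamma$ on $\Z$ with $a\cdot n=n+1$. This is a closed, shift-invariant subset of $(\{-J,\dots,J\}^S)^\Z$. By Lemma~\ref{le:periodic}, applied with $X=\Z$, all its points are periodic.

A subshift with this property is finite, by a classical argument. Indeed, two of its points that agree at all negative positions are equal. By compactness, there is $r$ such that the symbols at positions $-r,\dots,-1$ determine the symbol at position $0$. These $r$ symbols then determine all the later ones and, by periodicity, the whole point. Let $q$ be a common period of the finitely many points of $\Sigma$.

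Now take an $L$-fine action and a point $x$. By Lemmas~\ref{le:paths}(a) and~\ref{le:exits}, the assumption of Lemma~\ref{le:periodic} holds with $J_s=J$. The resulting functions $j_s$ are periodic, and are bounded by $J$ outside a finite set. So $(j_s)_{s\in S}\in\Sigma$, and each $j_s$ is $q$-periodic. With $j=j_s(0)$, we have $sx_{qn}=x_{j+qn}$ whenever $sx_{qn}\in O$, and this excludes at most $B$ values of $n$. \hfill$\square$

\section{Solvable actions containing a generic diffeomorphism}\label{sec:proofs}

\subsection{Approximation by finitary actions}
Both main theorems rest on the following result, in which the image of $a$ is kept fixed and the other generators are perturbed.

\begin{proposition}\label{prop:approx}
Let $\Gamma$ be a virtually solvable group with a finite symmetric generating set $S$, and let $a\in\Gamma$. There is a residual set $\cR(\Gamma,a)\subset\cR_0$ with the following property. For every $f\in\cR(\Gamma,a)$, every homomorphism $\rho\colon\Gamma\to\Diff^1(M)$ with $\rho(a)=f$ and every $\vep>0$, there is a homomorphism
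\[
\rho'\colon\Gamma\to\Fin(f)\rtimes\langle f\rangle
\]
such that $\rho'(a)=f$ and $\rho'(s)$ is $\vep$-close to $\rho(s)$ for all $s\in S$.
\end{proposition}

\begin{proof}
Choose a countable basis of open subsets $W$ of $\Diff^1(M)^S$, each contained in $(\Lip_K)^S$ for some integer $K$. The closure $\overline W$ of $W$ in $\Homeo(M)^S$ is compact. The homomorphisms $\lambda\colon\Gamma\to\Homeo(M)$ with $(\lambda(s))_{s\in S}\in\overline W$ correspond to a closed subset of $\overline W$. Hence the set $\cA_W$ of their values $\lambda(a)$ is compact in $\Homeo(M)$. In particular $\cA_W\cap\Diff^1(M)$ is closed in the $C^1$-topology, and its boundary is nowhere dense. Define $\cR(\Gamma,a)$ by removing these countably many boundaries from $\cR_0$.

Let $f$, $\rho$ and $\vep$ be as in the statement. We may assume that $\vep$ is as small as we wish.

\smallskip\noindent\emph{First step: construction of $\rho'$.}
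Choose $W\subset(\Lip_K)^S$ in the basis, containing $(\rho(s))_{s\in S}$, such that $g_s$ is $\vep$-close to $\rho(s)$ for all $(g_s)\in W$ and $s\in S$. The same then holds on $\overline W$. As $f\in\cA_W\cap\cR(\Gamma,a)$, the set $\cA_W$ contains a $C^1$-neighborhood of $f$. Take a neighborhood $\cU\subset\cA_W$ given by Lemma~\ref{le:franks}. Its closure $\cX$ in $\Homeo(M)$ is also contained in $\cA_W$.

Pick a sequence $\phi_k\to f$ in the residual subset of $\cX$ given by Proposition~\ref{prop:short}, and homomorphisms $\rho_k\colon\Gamma\to\Homeo(M)$ with $\rho_k(a)=\phi_k$ and $(\rho_k(s))_{s\in S}\in\overline W$. Along a subsequence, $\rho_k$ converges to a homomorphism $\rho'\colon\Gamma\to\Homeo(M)$. It satisfies $\rho'(a)=f$, and $\rho'(s)$ is $\vep$-close to $\rho(s)$ for all $s\in S$. We fix $s\in S$ and write $g=\rho(s)$ and $g'=\rho'(s)$. We have to show that $f^{-j}g'\in\Fin(f)$ for some $j$.

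\smallskip\noindent\emph{Second step: behavior along each orbit.}
The set
\[
X_k=M\setminus\bigcup_{\gamma\in\Gamma}\partial\Fix(\rho_k(\gamma))
\]
is $\rho_k$-invariant, and it is dense by Baire's theorem. An element $\rho_k(\gamma)$ that fixes a point of $X_k$ is the identity near that point. Thus $\phi_k$ has no periodic point in $X_k$, by Proposition~\ref{prop:short}(a), and every simple cycle in $X_k$ defines a simple relation. By Proposition~\ref{prop:short}(b), the action on $X_k$ is $L$-fine for the function $L(m)=L(K,m)$, which does not depend on $k$. Let $q,B,J$ be given by Proposition~\ref{prop:fine}, and consider the closed sets
\[
F_j=\big\{x\in M:\#\{n\in\Z: g'(f^{qn}x)\ne f^{j+qn}x\}\le B\big\},\qquad|j|\le J .
\]

These sets cover $M$. To see this, approximate $x\in M$ by points $z_k\in X_k$. Along a subsequence, Proposition~\ref{prop:fine} assigns the same integer $j$ to all the $z_k$. If $g'(f^{qn}x)\ne f^{j+qn}x$ for $B+1$ values of $n$, then $\rho_k(s)(\phi_k^{qn}z_k)\ne\phi_k^{j+qn}z_k$ for the same values of $n$ and all large $k$, which is impossible. So $x\in F_j$.

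\smallskip\noindent\emph{Third step: a single $F_j$ is the whole manifold.}
For $j\ne j'$ we have $F_j\cap F_{j'}\subset\Fix(f^{j-j'})$. Hence the sets $F_j$ are pairwise disjoint outside the finite set $\Pi=\bigcup_{1\le n\le2J}\Fix(f^n)$. Each connected component of $M\setminus\Pi$ is therefore contained, together with its closure, in one of them. If $d\ge2$ then $M\setminus\Pi$ is connected and dense, and so some $F_j$ equals $M$.

Suppose that $d=1$. Then $f$ has finitely many periodic points, as their periods are bounded. Let $p\in\Pi$, and let the two arcs adjacent to $p$ be contained in $F_j$ and $F_{j'}$. It is enough to prove that $j=j'$. Since $p\in F_j\cap F_{j'}$ is periodic, $g'(p)=f^j(p)=f^{j'}(p)$. The point $p$ is a sink or a source. Iterating a nearby point of $F_j\setminus\{p\}$, forwards or backwards, we find points $y\ne p$ arbitrarily close to $p$ with $g'(y)=f^j(y)$. As $g-g'$ is $\vep$-Lipschitz, it follows that $\|Dg(p)-Df^j(p)\|\le\vep$. The same holds for $j'$. Consequently
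\[
\Jac f^{j-j'}(p)=\Jac f^j(p)/\Jac f^{j'}(p)=1+O(\vep),
\]
where the implied constant depends only on $g$. If $j\ne j'$, hyperbolicity keeps the left-hand side away from $1$ by an amount that depends only on $f$. So $j=j'$ when $\vep$ is small.

Thus $F_j=M$ for some $j$ in every dimension. Applying this to $x,f(x),\dots,f^{q-1}(x)$, we see that $f^{-j}g'$ moves $f^n(x)$ for at most $qB$ values of $n$, for every $x\in M$. Hence $f^{-j}g'\in\Fin(f)$.
\end{proof}

We can now define $\cR$ as the intersection of the sets $\cR(\Gamma,a)$ over the following countable collection of pairs, with a generating set fixed for each:
\begin{itemize}
\item[(1)] the pairs in which $\Gamma$ is finitely presented and virtually solvable, taken up to isomorphism;
\item[(2)] the pairs $(\mathbb F/Q^{(\ell)},a)$ with $S=\{a^{\pm1},b^{\pm1}\}$, where $\mathbb F$ is the free group on $a,b$, the subgroup $Q\subset\mathbb F$ is normal of finite index, and $Q^{(\ell)}$ is a term of its derived series.
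\end{itemize}

\subsection{Proof of Theorem~\ref{thm:A}}
Choose $a\in\Gamma$ with $\rho(a)=f$. Given $\vep>0$, take $\rho'$ as in Proposition~\ref{prop:approx}. Composing $\rho'$ with the projection onto $\langle f\rangle\simeq\Z$ gives a homomorphism $\chi\colon\Gamma\to\Z$ with $\chi(a)=1$ and $\rho'(\ker\chi)\subset\Fin(f)$. Let $H\subset\ker\chi$ be the finitely generated subgroup given by Theorem~\ref{thm:BS}, and let $Y$ be the set of points moved by some element of $\rho'(H)$.

The set $Y$ is the union of the sets moved by finitely many generators, all of which lie in $\Fin(f)$. So $\{n\in\Z: f^n(y)\in Y\}$ is finite for every $y\in M$. On the other hand, Theorem~\ref{thm:BS} implies that $f(Y)\subset Y$ or $f^{-1}(Y)\subset Y$. Hence $Y$ is empty. Thus $\rho'(H)$ is trivial and $\rho'(\Gamma)=\langle f\rangle$.

We have shown that, for each $s\in S$ and each $\vep>0$, some power of $f$ is $\vep$-close to $\rho(s)$. By \eqref{eq:growth}, the exponents of these powers remain bounded as $\vep\to0$. Therefore $\rho(s)$ is itself a power of $f$. \hfill$\square$

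\subsection{Proof of Theorem~\ref{thm:B}}
We first show that finitary approximations control the derivative at periodic points.

\begin{lemma}\label{le:jet}
Let $p$ be a periodic point of $f\in\cR_0$. There is $c_p>0$ such that, if $g'$ is $\vep$-close to $g\in\Diff^1(M)$ and $f^{-j}g'\in\Fin(f)$, then
\[
|g(p)-f^j(p)|\le\vep\qquad\text{and}\qquad\|Dg(p)-Df^j(p)\|\le c_p\,\vep .
\]
\end{lemma}

\begin{proof}
The first inequality holds because $g'(p)=f^j(p)$. Let $k$ be the minimal period of $p$, and put $A=Df^k(p)$ and $\Theta=Dg(p)-Df^j(p)\colon T_pM\to\R^\nu$. We claim that every non-zero $v\in T_pM$ satisfies
\begin{equation}\label{eq:good}
|\Theta A^nv|\le\vep|A^nv|\quad\text{for all but finitely many }n\in\Z .
\end{equation}
Fix $n$ and let $z_t=f^{kn}(\exp_p tv)$. As $t\to0^+$ we have
\begin{align*}
|(g-f^j)(z_t)-(g-f^j)(p)|&=t|\Theta A^nv|+o(t),\\
|(g-g')(z_t)-(g-g')(p)|&\le\vep\dist(z_t,p)=\vep t|A^nv|+o(t).
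\end{align*}
So, if the inequality in \eqref{eq:good} fails for $n$, then $g'(z_t)\ne f^j(z_t)$ for all small $t>0$. If it failed for infinitely many $n$, the number of times at which $f^{-j}g'$ moves the orbit of $\exp_p tv$ would be unbounded as $t\to0^+$. This contradicts the definition of $\Fin(f)$, and proves the claim.

By (G1), $T_pM$ is a direct sum of $A$-invariant lines and planes, and on each plane $A$ is linearly conjugate to a multiple of a rotation by an angle not in $\pi\Z$. On each line, \eqref{eq:good} shows that $\Theta$ has norm at most $\vep$. For $v$ in one of the planes, choose $n$ so that the inequality in \eqref{eq:good} holds for both $n$ and $n+1$. The angle between $A^nv$ and $A^{n+1}v$ is bounded away from $0$ and $\pi$ in terms of $A$ alone. Hence the norm of $\Theta$ on this plane is at most a constant, depending only on $A$, times $\vep$. Summing over the decomposition proves the lemma.
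\end{proof}

Let $f\in\cR$, let $G$ be a virtually solvable group containing $f$, and let $g\in G$. Since $\langle f,g\rangle$ is virtually solvable, the homomorphism $\mathbb F\to G$ given by $a\mapsto f$, $b\mapsto g$ factors through one of the groups in (2). By Proposition~\ref{prop:approx}, for each $\vep>0$ there are an integer $j(\vep)$ and a homeomorphism $g'$, $\vep$-close to $g$, such that $f^{-j(\vep)}g'\in\Fin(f)$.

Lemma~\ref{le:jet} at one periodic point, together with \eqref{eq:growth}, shows that $j(\vep)$ remains bounded as $\vep\to0$. So $j(\vep)$ takes a constant value $j$ along a sequence $\vep\to0$. By Lemma~\ref{le:jet} again, $g$ and $f^j$ have the same value and the same derivative at every periodic point. By (G2) and continuity, this holds at every point of $\Omega(f)$, that is, $f^{-j}g\in T(f)$. Finally, $G\cap T(f)$ is normalized by $f$, and $T(f)\cap\langle f\rangle$ is trivial by \eqref{eq:growth}. This gives the required decomposition. \hfill$\square$

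\subsection{Proof of Corollary~\ref{cor:maximal}}
By Thurston's stability theorem~\cite{Th}, the group of $C^1$-diffeomorphisms of a connected manifold that fix a given point, with derivative equal to the identity there, is locally indicable. This applies to $T(f)$. A finitely generated subgroup of $T(f)\rtimes\langle f\rangle$ either lies in $T(f)$ or projects onto an infinite cyclic group. So the first assertion follows from Theorem~\ref{thm:B}.

If $\Omega(f)=M$ then $T(f)$ is trivial, and thus (i) implies (ii). Since $\Z\wr\Z$ is solvable and not cyclic, (ii) implies (iii). Example~\ref{ex:wreath} below shows that (iii) implies (i). \hfill$\square$

\section{Some examples}\label{sec:examples}

The following classical constructions, based on disjoint supports, show the role of our hypotheses. We start with finite presentability, which cannot be weakened to finite generation in Theorem~\ref{thm:A}.

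\begin{example}\label{ex:wreath}
Let $f$ be any diffeomorphism with $\Omega(f)\ne M$, and let $V$ be an open ball whose iterates are pairwise disjoint. If $H$ is a group of diffeomorphisms supported in $V$, then the conjugates $f^nHf^{-n}$ have disjoint supports and generate their direct sum. This sum preserves $V$, so it contains no non-trivial power of $f$. Hence $\langle H,f\rangle\simeq H\wr\Z$. Taking $H$ infinite cyclic, we see that $f$ belongs to a copy of the two-generated metabelian group $\Z\wr\Z$.
\end{example}

For the next two examples, fix a smoothly embedded closed $d$-disc $\Delta\subset M$. Let $\mathcal O\subset\Diff^1(M)$ be the non-empty open set of diffeomorphisms that send $\Delta$ into its interior, preserving its orientation. We use the disc theorem~\cite{Pa}: two equally oriented $C^1$-embeddings of a closed $d$-disc into $\operatorname{int}\Delta$ differ by a diffeomorphism compactly supported in $\operatorname{int}\Delta$.

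Although Theorem~\ref{thm:BS} holds for all finitely presented groups without free subgroups of rank two, Theorem~\ref{thm:A} does not.

\begin{example}\label{ex:F}
Thompson's group has the presentation
\[
F=\big\langle a,b\ \big|\ [a^{-1}b,\,aba^{-1}],\ [a^{-1}b,\,a^2ba^{-2}]\big\rangle .
\]
It has no free subgroup of rank two, and all its proper quotients are abelian (see~\cite{BrS,CFP}). We claim that $\mathcal O\subset\cD(F,a)$. The argument is the usual one for producing copies of $F$ on the line (cf.~\cite{KKL}).

Given $f\in\mathcal O$, choose a diffeomorphism $g$ supported in $\Delta$ and equal to $f$ on $f(\Delta)$. Then $f^{-1}g$ is the identity on $f(\Delta)$, while $fgf^{-1}$ and $f^2gf^{-2}$ are supported in $f(\Delta)$. So $a\mapsto f$, $b\mapsto g$ defines a homomorphism. If $f$ and $g$ commuted, then $g=f^2gf^{-2}$ would be supported in $f^2(\Delta)$, whereas $g$ moves every point of $f(\Delta)\setminus f^2(\Delta)$. The image is thus non-abelian, and the homomorphism is injective.
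\end{example}

Finally, Theorem~\ref{thm:B} does not extend to elementary amenable groups.

\begin{example}\label{ex:EA}
We adapt a construction used by Brin~\cite{Br} on the interval. Given $f\in\mathcal O$, choose a diffeomorphism $h$ supported in $\Delta$ such that the discs $h^n(f(\Delta))$, $n\in\Z$, are pairwise disjoint. Put $h_k=f^khf^{-k}$. The maps $h_1,\dots,h_k$ are supported in $f(\Delta)$, so
\[
\langle h_0,\dots,h_k\rangle\simeq\langle h_1,\dots,h_k\rangle\wr\Z .
\]
By induction these groups are solvable. Therefore $\langle h_k:k\in\Z\rangle$ is an increasing union of solvable groups. It is normal in $\langle f,h\rangle$ with cyclic quotient, and so $\langle f,h\rangle$ is elementary amenable. However, $f$ has a fixed point in $f(\Delta)$ by Brouwer's theorem, and $h$ moves this point. Thus $h$ does not agree with any power of $f$ on $\Omega(f)$.
\end{example}

\begin{thebibliography}{99}

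\bibitem{BS} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978), 258--278.

\bibitem{BCVW} C. Bonatti, S. Crovisier, G. Vago and A. Wilkinson, \emph{Local density of diffeomorphisms with large centralizers}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 925--954.

\bibitem{BCW} C. Bonatti, S. Crovisier and A. Wilkinson, \emph{The $C^1$ generic diffeomorphism has trivial centralizer}, Publ. Math. IH\'ES 109 (2009), 185--244; arXiv:0804.1416.

\bibitem{BMNR} C. Bonatti, I. Monteverde, A. Navas and C. Rivas, \emph{Rigidity for $C^1$ actions on the interval arising from hyperbolicity I: solvable groups}, Math. Z. 286 (2017), 919--949.

\bibitem{Bo} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012), 1250016.

\bibitem{Br} M. Brin, \emph{Elementary amenable subgroups of R. Thompson's group $F$}, Internat. J. Algebra Comput. 15 (2005), 619--642.

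\bibitem{BrS} M. Brin and C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. 79 (1985), 485--498.

\bibitem{BW} L. Burslem and A. Wilkinson, \emph{Global rigidity of solvable group actions on $S^1$}, Geom. Topol. 8 (2004), 877--924.

\bibitem{CFP} J. Cannon, W. Floyd and W. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem{Fr} J. Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. 158 (1971), 301--308.

\bibitem{Go} N. Gourmelon, \emph{A Franks' lemma that preserves invariant manifolds}, Ergodic Theory Dynam. Systems 36 (2016), 1167--1203.

\bibitem{HX} S. Hurtado and J. Xue, \emph{Global rigidity of some abelian-by-cyclic group actions on $\mathbb T^2$}, arXiv:1909.10112.

\bibitem{KKL} S.-h. Kim, T. Koberda and Y. Lodha, \emph{Chain groups of homeomorphisms of the interval}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 797--820.

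\bibitem{Ko} N. Kopell, \emph{Commuting diffeomorphisms}, Global Analysis, Proc. Sympos. Pure Math. XIV, Amer. Math. Soc., 1970, 165--184.

\bibitem{Mc} A. McCarthy, \emph{Rigidity of trivial actions of abelian-by-cyclic groups}, Proc. Amer. Math. Soc. 138 (2010), 1395--1403.

\bibitem{Pa} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960), 274--277.

\bibitem{PM} J. Palis and W. de Melo, \emph{Geometric theory of dynamical systems}, Springer, 1982.

\bibitem{PY} J. Palis and J.-C. Yoccoz, \emph{Rigidity of centralizers of diffeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989), 81--98.

\bibitem{Pu} C. Pugh, \emph{An improved closing lemma and a general density theorem}, Amer. J. Math. 89 (1967), 1010--1021.

\bibitem{Sm} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer 20 (1998), no.~2, 7--15.

\bibitem{Th} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974), 347--352.

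\bibitem{To} Y. Togawa, \emph{Centralizers of $C^1$-diffeomorphisms}, Proc. Amer. Math. Soc. 71 (1978), 289--293.

\bibitem{WX} A. Wilkinson and J. Xue, \emph{Rigidity of some abelian-by-cyclic solvable group actions on $\mathbb T^N$}, arXiv:1902.01003.

\end{thebibliography}

\end{document}
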